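\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathtools,enumerate,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\NA}{\overline{\mathrm{NA}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ddb}{\partial\overline\partial}
\newcommand{\ol}{\overline}
\newcommand{\ip}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
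\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The cone theorem on pluriclosed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Mori's cone theorem on every compact complex $n$-fold carrying a pluriclosed metric: the cone of closed positive currents of bidimension $(1,1)$ is generated by its $K$-nonnegative part and by rational curves of anticanonical degree at most $n+1$. The curves are produced by the pluriclosed flow. We show that every finite-time singularity of this flow collapses such a curve.
\end{abstract}
\maketitle

\section{Introduction}
Let $Y$ be a compact connected complex manifold of dimension $n$. A \textit{pluriclosed metric} on $Y$ is a Hermitian metric $\omega$ with $\ddb\omega=0$, and a \textit{rational curve} is the image of a nonconstant holomorphic map $\mathbb P^1\to Y$. For projective $Y$, Mori \cite{mori79,mori82} showed that a curve of negative canonical degree forces the existence of a rational curve, and that rational curves span all $K_Y$-negative extremal rays of the cone of curves.

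This fails for general complex manifolds. The twistor space of a flat $4$-torus is a family of complex tori over $\mathbb P^1$, with a section whose normal bundle is $\mathcal O(1)^{\oplus2}$. Its pullback to an elliptic double cover of $\mathbb P^1$ contains a curve of canonical degree $-4$, but no rational curve.

We show that a pluriclosed metric is enough to restore Mori's theorem. The \textit{Aeppli group} $H^{1,1}_A(Y,\R)$ is the finite-dimensional space of real $\ddb$-closed $(1,1)$-forms modulo the forms $\ol\partial\alpha+\partial\ol\alpha$, where $\alpha$ has type $(1,0)$. Each closed positive current of bidimension $(1,1)$ defines a linear functional on this space. We write $\NA(Y)$ for the cone of these functionals.

\begin{introtheorem}\label{thm cone}
Suppose $Y$ admits a pluriclosed metric $\omega$. Then there is an at most countable family of rational curves $C_i$ with $0<-K_Y\cdot C_i\le n+1$ such that
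$$\NA(Y)=\NA(Y)_{K_Y\ge0}+\sum_i\R_{\ge0}[C_i].$$
For each $\varepsilon>0$, only finitely many $C_i$ satisfy $(K_Y+\varepsilon[\omega])\cdot C_i<0$.
\end{introtheorem}

Specialising Theorem \ref{thm cone} to manifolds without rational curves gives:

\begin{introcorollary}
If $Y$ admits a pluriclosed metric and contains no rational curve, then $K_Y$ has nonnegative degree on every curve, and on every closed positive current of bidimension $(1,1)$.
\end{introcorollary}

Beyond the projective case, the cone theorem was obtained for K\"ahler threefolds in \cite{HP}. For K\"ahler manifolds of any dimension, it follows from Ou's uniruledness criterion \cite{ou} together with \cite{CH,HaP}. Our proof is analytic, and it uses neither these results nor reduction to positive characteristic.

The rational curves come from the \textit{pluriclosed flow} of Streets and Tian \cite{ST10},
$$\frac{\partial}{\partial t}\omega(t)=-(\rho^B_{\omega(t)})^{1,1},\qquad\omega(0)=\omega_0.$$
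Here $\omega_0$ is any pluriclosed metric and $\rho^B$ is the Bismut--Ricci form. The Aeppli class of $\omega(t)$ is $[\omega_0]-2\pi tc_1(Y)$. Throughout, $[0,\tau)$ is the maximal interval of smooth existence.

\begin{introtheorem}\label{thm flow}
If $\tau<\infty$, then $Y$ contains a rational curve $C$ with $0<-K_Y\cdot C\le n+1$ and
$$\int_C\omega(t)=2\pi(\tau-t)(-K_Y\cdot C)\qquad\text{for all }t\in[0,\tau).$$
\end{introtheorem}

Since areas stay positive along the flow, Theorem \ref{thm flow} determines the existence time:

\begin{introcorollary}\label{cor time}
With the convention $\inf\emptyset=\infty$, we have
$$\tau=\inf\left\{\frac{\int_C\omega_0}{2\pi(-K_Y\cdot C)}:\ C\text{ a rational curve},\ 0<-K_Y\cdot C\le n+1\right\}.$$
In particular, the flow is immortal if and only if $Y$ has no $K_Y$-negative rational curve.
\end{introcorollary}

Corollary \ref{cor time} is stronger than the Streets--Tian maximal existence conjecture \cite[Conjecture 5.2]{ST13}, which asks only that the flow exist while its Aeppli class contains a metric. That conjecture was proved in the literature for manifolds of nonpositive bisectional curvature \cite{S16}, minimal non-K\"ahler surfaces of nonnegative Kodaira dimension \cite{GJS}, nilmanifolds and certain solvmanifolds and torus bundles \cite{FSV}, and K\"ahler manifolds \cite{S26}. Further cases are listed in \cite{FSV}.

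Corollary \ref{cor time} also gives immortality whenever $c_1(Y)=0$ in real cohomology. For balanced $Y$, this is the existence part of a conjecture of Fino and Vezzoni \cite[Conjecture 1.2]{FV}, which Kwong \cite{kwong} proved for invariant metrics on compact quotients of homogeneous spaces. We do not study convergence.

Both theorems follow from two statements about the least area of a rational curve,
$$m(t):=\inf_C\frac1{2\pi}\int_C\omega(t)\in(0,\infty].$$
By a \textit{disc} we mean a holomorphic map $f:\DD\to Y$ of finite area, where $\DD\subset\C$ is the unit disc. We set $A_t(f):=\frac1{2\pi}\int_\DD f^*\omega(t)$.

\begin{introtheorem}\label{thm tech 1}
Let $s\in[0,\tau)$ and $a_0<m(s)$, and put $a(t):=a_0-(n+1)(t-s)$. Then $m(t)>a(t)$ for all $t\in[s,\tau)$. Moreover, there is a constant $K_0$ such that $|f'(0)|_{\omega_0}\le K_0$ whenever $t\in[s,\tau)$ and $f$ is a disc with $A_t(f)\le a(t)$.
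\end{introtheorem}

\begin{introtheorem}\label{thm tech 2}
If $\tau<\infty$, then $m(s)\le(n+1)(\tau-s)$ for all $s\in[0,\tau)$.
\end{introtheorem}

The shrinking Fubini--Study metric on $\mathbb P^n$ shows that the constant $n+1$ is sharp.

\subsection{Article outline and proof strategy}
Section \ref{sec 2} proves Theorem \ref{thm tech 1}. We move a disc at random, backwards in time, so that its centre stays fixed and each boundary point performs Brownian motion for $\omega(t)$. Along the pluriclosed flow, the curvature and torsion terms in the drift of the area cancel. One Blaschke factor removes the random fluctuation of the area, which then grows at rate at most $n+1$ (Proposition \ref{prop discs}).

Section \ref{sec 3} proves Theorem \ref{thm tech 2}. If the random discs are too small to bubble, then a weighted volume form stays bounded. For K\"ahler metrics this ends the proof. In general a torsion term remains, and we show that it is negligible by combining the random discs with an entropy estimate.

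Section \ref{sec 4} deduces Theorems \ref{thm cone} and \ref{thm flow}, and Appendix \ref{sec A} contains the local computations.

Several tools come from earlier work. Boundary-unitary frames, the K\"ahler form of the second variation formula \eqref{area formula} without the Blaschke factor, and the use of dilations to control the boundary of a disc appear in the proof of Kobayashi's ampleness conjecture in \cite{OAI}. The dilaton flow and the monotonicity of its scalar curvature are due to Streets \cite{S23}, and the evolution of the weighted volume form is in \cite{S26}. The entropy monotonicity is Perelman's \cite{perelman}, extended to flows with torsion in \cite{OSW}.

\section{Proof of Theorem \ref{thm tech 1}}\label{sec 2}
We identify a real $(1,1)$-form $\sqrt{-1}\chi_{i\bar j}dz^i\wedge d\bar z^j$ with the tensor $\chi$. Thus $g=g(t)$ corresponds to $\omega(t)$, and $\ddb k$ denotes the tensor $\partial_i\partial_{\bar j}k$. Unless stated otherwise, traces and norms use $g(t)$. Put $\Delta:=\tr\ddb$ and $\Box:=\partial_t-\Delta$. For a $(1,0)$-form $\alpha$, set
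$$(B\alpha)_{i\bar j}:=\partial_{\bar j}\alpha_i,\qquad D\alpha:=B\alpha+(B\alpha)^*.$$
The Chern torsion is $T_{ip\bar q}=\partial_ig_{p\bar q}-\partial_pg_{i\bar q}$, and $\eta_i:=g^{p\bar q}T_{ip\bar q}$. The flow reads \cite{ST10,ST13}
\begin{equation}\label{flow}
\partial_tg=-\rho,\qquad\rho:=-\ddb\log\det g+D\eta.
\end{equation}

Fix a smooth embedding $\iota$ of $Y$ in a Euclidean space. For a disc $f$, the map $\iota\circ f$ lies in $W^{1,2}(\DD)$, so $f$ has boundary values in $L^2(\partial\DD)$. Let $\oint$ denote the mean over $\zeta\in\partial\DD$, and let $dS$ be Lebesgue measure. Define
$$A_\chi(f):=\frac1\pi\int_\DD\chi(f',\ol{f'})\,dS,\qquad N_\chi(f):=\frac1\pi\int_\DD\log\frac1{|z|^2}\,\chi(f',\ol{f'})\,dS.$$
Then $A_t=A_{g(t)}$, and Jensen's formula says $N_{\ddb k}(f)=\oint k\circ f-k(f(0))$. Let $G_f\ge0$ be the Green potential with $\partial_z\partial_{\bar z}G_f=-|f'|_{g_0}^2$, so that $G_f(0)=N_{g_0}(f)$.

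We use removal of singularities and Gromov compactness for curves of bounded area in a compact Hermitian manifold \cite{hummel}. In particular, $m(t)$ is attained when it is finite. It is either continuous in $t$ or identically infinite.

\begin{lemma}\label{lem compact}
Let $a<m$ be a continuous function on a compact interval $I\subset[0,\tau)$, and let
$$\X:=\{(t,f):t\in I,\ A_t(f)\le a(t)\}.$$
Then $(1-|z|^2)|f'(z)|_{g_0}$ and $G_f$ are uniformly bounded on $\X$, and $\X$ is compact for locally uniform convergence. The functionals $N_\chi$ and the boundary value map to $L^2(\partial\DD)$ are continuous on $\X$.
\end{lemma}
\begin{proof}
If $|f'(0)|_{g_0}$ were unbounded, Brody's rescaling would give a nonconstant entire curve with $A_t\le a(t)$ for some $t\in I$. It would extend to a rational curve, contradicting $a<m$. Since $\X$ is invariant under automorphisms of $\DD$, the derivative bound follows. Together with the area bound, it bounds $G_f(0)$, and hence $G_f$.

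Compactness follows from the Arzel\`a--Ascoli theorem and Fatou's lemma. The functional $N_\chi$ is continuous because its weight vanishes on $\partial\DD$. Boundary values are continuous because the trace $W^{1,2}(\DD)\to L^2(\partial\DD)$ is compact.
\end{proof}

For a holomorphic family of discs $f_w$, with $w\in\C^n$ near $0$, let $\cL:=\sum_j\partial_{w_j}\partial_{\bar w_j}|_{w=0}$. In the next lemma, all discs, families and sections are smooth up to $\partial\DD$.

\begin{lemma}\label{lem variation}
Fix $t$ and a disc $f$. There are holomorphic sections $X_1,\dots,X_n$ of $f^*T^{1,0}Y$, vanishing at $0$ and orthonormal on $\partial\DD$, with the following property. If $f_0=f$ and $\partial_{w_j}f_w|_{w=0}=X_j$, then
$$\partial_{w_j}A_t(f_w)|_{w=0}=0,\qquad\cL A_t(f_w)\le\partial_tA_t(f)+n+1.$$
Moreover, $\cL\,k(f_w(\zeta))=(\Delta k)(f(\zeta))$ for smooth $k$ and $\zeta\in\partial\DD$, and $\cL N_\chi(f_w)=\oint(\tr\chi)\circ f$ for closed $\chi$.
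\end{lemma}
\begin{proof}
Take a holomorphic frame of $f^*T^{1,0}Y$. Its Gram matrix on $\partial\DD$ factorises as $\Theta^*\Theta$, where $\Theta$ is holomorphic on $\DD$, and smooth and invertible on $\ol\DD$ \cite{WM,donaldson}. Multiplying by $\Theta^{-1}$, we obtain a holomorphic frame $E_1,\dots,E_n$ which is orthonormal on $\partial\DD$.

Consider a one-parameter family with variation field $X$, and let $\Omega$ be the pullback of $g$ under $(z,w)\mapsto f_w(z)$. Since $\partial_w\Omega_{z\bar z}=\partial_z\Omega_{w\bar z}+T(X,f',\ol{f'})$, the derivative $\partial_wA_t$ is the linear functional
$$\delta A(X)=\oint\ip{X,\zeta f'}+\frac1\pi\int_\DD T(X,f',\ol{f'})\,dS.$$
After a constant unitary change of frame, $\delta A(zE_j)=0$ for $j\ge2$. If also $\delta A(zE_1)=0$, put $b:=1$. Otherwise, consider $b_q(z):=(z-q)/(1-\bar qz)$. By dominated convergence, the function $q\mapsto\delta A(zb_qE_1)$ extends continuously to $\ol\DD$, with boundary values $-q\,\delta A(zE_1)$. These have winding number one, so the function vanishes at some $q\in\DD$, and we put $b:=b_q$. Define
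$$X_1:=zbE_1,\qquad X_j:=zE_j\quad(j\ge2).$$
Then $\delta A(X_j)=0$ for all $j$.

The pluriclosed condition for $\Omega$ is equivalent to
\begin{equation}\label{second var}
\partial_w\partial_{\bar w}\Omega_{z\bar z}=\partial_z\partial_{\bar z}|X|^2-2\re\partial_{\bar z}\big(T(f',X,\ol X)\big).
\end{equation}
Let $H$ be the Gram matrix of the $X_j$. Since $H=\mathrm{Id}$ on $\partial\DD$, there we have $\partial_z\tr H=\partial_z\log\det H$ and $\sum_jT(f',X_j,\ol{X_j})=\eta(f')$. Summing \eqref{second var} and applying Stokes' theorem gives
$$\cL A_t=\oint\zeta\,\partial_z\log\det H-2\re\oint\zeta\,\eta(f').$$
Now $\det H=|z|^{2n}|b|^2\det\ip{E_i,E_j}$, and $\ddb\log\det\ip{E_i,E_j}=f^*\ddb\log\det g$. By Stokes' theorem and \eqref{flow},
\begin{equation}\label{area formula}
\cL A_t=n+\deg b-A_\rho(f)=n+\deg b+\partial_tA_t(f).
\end{equation}

The formula for $k$ is the chain rule. For closed $\chi$, identity \eqref{second var} holds without the torsion term, so the formula for $N_\chi$ follows from Jensen's formula and $X_j(0)=0$.
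\end{proof}

\begin{proposition}\label{prop discs}
Let $\tau>t_0\ge t_1\ge\dots\ge t_p\ge0$, and let $f_0$ be a disc. Suppose
$$a(t):=A_{t_0}(f_0)+(n+1)(t_0-t)<m(t)\qquad\text{on }[t_p,t_0].$$
Then there are random discs $f_1,\dots,f_p$ with $f_i(0)=f_0(0)$ and $A_{t_i}(f_i)\le a(t_i)$, for which the following are martingales in $i$:
\begin{enumerate}[(i)]
\item\label{m1} each Taylor coefficient of $f_i$ at $0$, in a fixed chart around $f_0(0)$;
\item\label{m2} the functions $k(t_i,f_i)|_{\partial\DD}\in L^2(\partial\DD)$ for $i\le j$, whenever $k$ is smooth and $\Box k=0$ on $[t_j,t_0]\times Y$;
\item\label{m3} $N_\chi(f_i)+\oint k(t_i,f_i)$, whenever $\chi$ is a fixed closed real $(1,1)$-form, $k$ is smooth and $\Box k=\tr\chi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\varepsilon>0$ with $a+2\varepsilon<m$, and let $\X$ be the compact space of Lemma \ref{lem compact} for the function $a+2\varepsilon$. Fix $\Lambda\ge1$. Call $(t,f)\in\X$ \textit{regular} if $f$ is smooth on $\ol\DD$ and $\cE(f):=\oint|f'|^2\le\Lambda$.

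\textit{Step 1: uniform families.} For large $C$, the function $\log|f'|^2_{g_0}-CG_f$ is subharmonic. For regular discs, the Poisson inequality and the bound on $G_f$ give $|f'(z)|^2\le C\Lambda/(1-|z|)$. Hence the regular discs are precompact in $C^0(\ol\DD,Y)$.

By \cite[Theorem 1.1]{forstneric}, the graph of a continuous map $\ol\DD\to Y$ which is holomorphic on $\DD$ has a neighbourhood in $\C\times Y$ that is biholomorphic, over $\C$, to an open subset of $\C\times\C^n$. Thus there are finitely many such charts, each with a fixed compact subset, such that every regular graph lies in one of these subsets. In that chart, we define
$$f_w:=f+\sum_jw_jX_j,$$
with $X_j$ constructed as in Lemma \ref{lem variation} from the coordinate frame.

The boundary Gram matrix $\Theta^*\Theta$ is uniformly positive and bounded in $W^{1,2}(\partial\DD)$. By the maximum principle, $\Theta$ and $\Theta^{-1}$ are uniformly bounded. Differentiating along the circle bounds the Hermitian part of $\sqrt{-1}\,\zeta\Theta'\Theta^{-1}$ in $L^2(\partial\DD)$. This matrix has only positive Fourier modes, so $\Theta'$ is bounded in $L^2(\partial\DD)$. Since $|b|\le1$ and $\int_\DD|b'|^2dS\le\pi$, the $X_j$ are bounded in $L^\infty\cap W^{1,2}(\DD)$.

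Consequently, $f_w$ is defined for $w$ in a fixed ball. On it, the area and each functional in \eqref{m1}--\eqref{m3} have $C^3$ bounds in $(t,w)$ which are uniform over regular pairs.

\textit{Step 2: a random walk.} Fix a small $h>0$, and start from $(t_0,f_0((1-h)z))$. Alternate the following two operations:
\begin{itemize}
\item \textit{Trim.} Replace $f(z)$ by $f(\varrho z)$, where $\varrho\in(0,1]$ is the largest radius for which the result is regular.
\item \textit{Move.} Replace $(t,f)$ by $(t-h,f_w)$, where the $w_j$ are independent and uniformly distributed in $\{\pm\sqrt h,\pm\sqrt{-h}\}$.
\end{itemize}
Stop if $A_t(f)>a(t)+\varepsilon$, or if the next move would pass $t_p$.

By Lemma \ref{lem variation} and Taylor's formula, a move changes the area by $O(h)$, with conditional mean at most $(n+1)h+O(h^{3/2})$. Trimming does not increase area. Hence the walk stays in $\X$. The martingale part of the area has total variance $O(h)$, so Doob's inequality shows that $\sup(A_t(f)-a(t))_+\to0$ in probability as $h\to0$. Since areas are nonnegative, the expected total area removed by trimming is at most $a(t_p)+o(1)$.

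Again by Lemma \ref{lem variation}, a move changes each functional in \eqref{m1}--\eqref{m3} by an amount of conditional mean $O(h^{3/2})$. A trim removes the area
$$A'=2\int_\varrho^1\cE(f(r\,\cdot))\,\frac{dr}r,$$
and $\cE(f(r\,\cdot))>\Lambda$ for $\varrho<r\le1$. Thus $\log(1/\varrho)\le A'/\Lambda$, and the boundary values move by at most $CA'/\sqrt\Lambda$ in $L^2$. Hence the total expected effect of trimming on each functional is at most $C/\sqrt\Lambda$, with $C$ independent of $\Lambda$ once $h$ is small.

\textit{Step 3: the limit.} Record the walk at the last grid time not less than each $t_i$, using its final state if it has stopped. Take subsequential limits of the joint laws on the compact space $\X^p$, first as $h\to0$ and then as $\Lambda\to\infty$. The area bound passes to the limit by lower semicontinuity. The functionals in \eqref{m1}--\eqref{m3} are continuous by Lemma \ref{lem compact}. Testing their increments against continuous functions of the earlier discs gives the martingale property.
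\end{proof}

\begin{proof}[Proof of Theorem \ref{thm tech 1}]
By Lemma \ref{lem compact}, there is $K_0$ such that $|f'(0)|_{g_0}\le K_0$ whenever $A_s(f)\le a_0$. Suppose $m>a$ on $[s,t]$ and $A_t(f)\le a(t)$. Proposition \ref{prop discs} gives a random disc $f_1$ with $A_s(f_1)\le a_0$ and $f'(0)=\EE f_1'(0)$. Therefore $|f'(0)|_{g_0}\le K_0$.

It remains to exclude a first time $t_*$ with $m(t_*)=a(t_*)$. A rational curve of least area at $t_*$ contains a disc $f$ with $|f'(0)|_{g_0}>K_0$ and $A_{t_*}(f)<a(t_*)$. The strict area inequality also holds slightly before $t_*$, contradicting the previous paragraph.
\end{proof}

\section{Proof of Theorem \ref{thm tech 2}}\label{sec 3}
Suppose, for a contradiction, that $\tau<\infty$ and $(n+1)(\tau-s)<a_0<m(s)$ for some $s$ and $a_0$. By Theorem \ref{thm tech 1}, Proposition \ref{prop discs} applies to any constant disc and any times in $[s,\tau)$. The resulting random discs satisfy
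\begin{equation}\label{bloch}
A_{t_i}(f_i)\le(n+1)(t_0-t_i),\qquad(1-|z|^2)|f_i'(z)|_{g_0}\le K_0.
\end{equation}
Below, $C$ denotes constants which may depend on the flow, $s$ and $a_0$, but not on time.

\subsection{The dilaton and the entropy}
Let $\nabla$ be the $(1,0)$-part of the Chern connection. For a $(1,0)$-form $\alpha$, put
$$\alpha^\sharp:=g^{i\bar j}\ol{\alpha_j}\,\partial_i,\qquad T_\alpha:=T(\alpha^\sharp,\cdot,\cdot),\qquad M\alpha:=(B\alpha)^*+T_\alpha.$$
For a real function $\phi$, define
\begin{gather*}
\xi_\phi:=\eta-\partial\phi,\qquad F_\phi:=\rho-D\xi_\phi,\qquad R_\phi:=\tr F_\phi-|\xi_\phi|^2,\\
W_\phi:=\rho-M\xi_\phi,\qquad\cR_\phi:=\big(|\nabla\xi_\phi|^2+|W_\phi|^2\big)^{1/2}.
\end{gather*}
A family of probability measures $\mu=\mu(t)$ is a \textit{conjugate heat solution} if $\frac d{dt}\int k\,d\mu=\int\Box k\,d\mu$ for all smooth $k$. The following identities are proved in Appendix \ref{sec A}.

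\begin{proposition}\label{prop id}
Suppose $\Box\phi=\frac12|T|^2$, and let $\mu=e^{-\psi}dV_g$ be a smooth conjugate heat solution. Put $v:=\xi_\psi$ and $h:=\phi-\psi$, so that $v=\xi_\phi+\partial h$.
\begin{enumerate}[(i)]
\item\label{id1} If $\Box k=0$ for $t\ge t'$, then $(t-t')|\partial k|^2\le\sup k(t')^2$.
\item\label{id2} We have $\partial_t(\log\det g-2\phi)=-\tr F_\phi$, $\partial_tF_\phi=\ddb\tr F_\phi$ and $\Box R_\phi=\cR_\phi^2$.
\item\label{id3} For every $(1,0)$-form $\alpha$, the function $\dv\alpha:=\tr B\alpha+\ip{\alpha,v}$ has $\mu$-integral zero. Moreover, $\int|T|^2d\mu\le C\int|v|^2d\mu$.
\item\label{id4} We have $\frac d{dt}\int h\,d\mu=\int R_\psi\,d\mu=\int(R_\phi+|\partial h|^2)\,d\mu$ and $\frac d{dt}\int R_\psi\,d\mu=\int\cR_\psi^2\,d\mu$.
\item\label{id5} Put $q:=|\partial h|^2$, $\cR:=\cR_\phi+\cR_\psi$ and $\Delta_\mu k:=\re\dv\partial k$. Then
$$|\nabla\partial h|\le\cR,\qquad|\partial q|\le2\cR\sqrt q,\qquad\big|\Delta_\mu q-2\re\ip{\partial\Delta_\mu h,\partial h}\big|\le\cR^2+2\cR q.$$
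\end{enumerate}
\end{proposition}

From now on, $\phi\ge0$ is the solution of $\Box\phi=\frac12|T|^2$ with $\phi(0)=0$, and we drop the subscript from $\xi,F,R,W$. Set
$$\ell:=\log\frac{\det g}{\det g_0}-2\phi,\qquad\rho_0:=-\ddb\log\det g_0,\qquad\sigma:=\tr F.$$
Then $F=\rho_0-\ddb\ell$ and $-\partial_t\ell=\sigma=R+|\xi|^2$, so $\Box\ell=-\tr\rho_0$. The maximum principle gives $R\ge-C$.

\begin{lemma}\label{lem ell}
We have $|\ell|\le C$. Moreover, $\int_0^\tau(|\sigma|+|\xi|^2)\,dt\le C$ at every point of $Y$.
\end{lemma}
\begin{proof}
For $t\ge s$, apply Proposition \ref{prop discs}\eqref{m3} to the constant disc at $x$. We obtain
$$-\ell(t,x)=\EE\Big[N_{\rho_0}(f_1)-\oint\ell(s,f_1)\Big],$$
where $A_s(f_1)\le a_0$. The right-hand side is bounded by Lemma \ref{lem compact}. The second claim follows by integrating $-\partial_t\ell=R+|\xi|^2$.
\end{proof}

We need two known facts about the flow.
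\begin{itemize}
\item If $\tau<\infty$, then $\lambda:=\tr_gg_0$ is unbounded on $[0,\tau)\times Y$ \cite{S16,JS,GJS}; see also \cite[Section 2]{FSV}.
\item There is a holomorphic extension $0\to\Omega^1_Y\to\mathcal Q\to T^{1,0}Y\to0$ with Hermitian metrics $\mathsf G(t)$ inducing constant multiples of $g^{-1}$ on the subbundle and of $g$ on the quotient, such that $-\mathsf G^{-1}\partial_t\mathsf G$ is the $g$-trace of the Chern curvature of $\mathsf G$ \cite{GJS}.
\end{itemize}
By the second fact, the Schwarz lemma computation for the identity of $\mathcal Q$ gives $\Box\log\tr_{\mathsf G(0)}\mathsf G\le C\lambda$. Define $u\ge0$ by $\Box u=\lambda$ and $u(0)=0$. The maximum principle yields
\begin{equation}\label{schwarz}
e^{-C(1+u)}g_0\le g\le e^{C(1+u)}g_0.
\end{equation}
By the first fact, $u$ is unbounded. Choose a sequence of points $(t_0,x_0)$ with
$$U:=u(t_0,x_0)=\max_{[0,t_0]\times Y}u\longrightarrow\infty.$$
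Then $t_0\to\tau$. We suppress the index of the sequence, and $o(U)$ refers to this limit.

Duhamel's formula, Proposition \ref{prop id}\eqref{id1} and \eqref{schwarz} show that $u(t_0)$ is $e^{CU}$-Lipschitz for $g_0$. Hence there is a smooth positive probability measure $\mu(t_0)\le e^{CU}dV_{g_0}$ with $\int u(t_0)\,d\mu(t_0)\ge U/2$. Extend it to a conjugate heat solution on $[0,t_0]$, and use the notation of Proposition \ref{prop id}. Write
$$r:=t_0-t,\qquad\iint k:=\int_0^{t_0}\!\!\int_Yk\,d\mu\,dt.$$
By the definition of $u$,
\begin{equation}\label{mass}
U/2\le\iint\lambda\le U.
\end{equation}
Our goal is to contradict the lower bound.

\begin{lemma}\label{lem entropy}
We have $\iint(q+r\cR^2)\le CU$.
\end{lemma}
\begin{proof}
Note that $h=\log(d\mu/dV_{g_0})-\ell-\phi$. Thus $\int h\,d\mu\le CU$ at time $t_0$, and $\int h\,d\mu\ge-C$ at time $0$ by Jensen's inequality. Proposition \ref{prop id}\eqref{id4} gives $\iint R_\psi=\iint(R+q)\le CU$. Since $R\ge-C$, this bounds $\iint q$.

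The functions $\int R\,d\mu$ and $\int R_\psi\,d\mu$ are bounded below, and their time integrals are at most $CU$. Their derivatives are $\int\cR_\phi^2\,d\mu$ and $\int\cR_\psi^2\,d\mu$. Multiplying these by $r$ and integrating by parts in time finishes the proof.
\end{proof}

\subsection{Averaging the flow in time}
For an increasing, strictly convex function $\theta(t)$, put
$$\Phi:=\int_0^t\theta\sigma,\qquad\alpha:=\int_0^t\theta'\xi,\qquad\Gamma:=\theta'(0)g_0+\int_0^t\theta''g.$$
Then
\begin{equation}\label{average}
\Gamma=\theta F-\theta(0)\rho_0+\theta'g-\ddb\Phi+D\alpha.
\end{equation}
Indeed, the two sides agree at $t=0$, and their derivatives agree because $\partial_tF=\ddb\sigma$ and $\partial_tg=-F-D\xi$. Taking the trace gives
\begin{equation}\label{average trace}
\Box\Phi=\tr\Gamma-n\theta'+\theta(0)\tr\rho_0-\tr D\alpha.
\end{equation}
At each time, $\xi\otimes\ol\xi\le|\xi|^2g$. Hence the Cauchy--Schwarz inequality gives
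\begin{equation}\label{CS}
|\alpha|^2\le\Big(\int_0^t\frac{(\theta')^2}{\theta''}|\xi|^2\Big)\tr\Gamma.
\end{equation}

\begin{remark}
Identity \eqref{average trace} also holds for $\theta(t)=t$. If $\omega_0$ is K\"ahler, then $\xi=0$, so $u=\Phi+nt$ is bounded by Lemma \ref{lem ell}. This is already a contradiction. The rest of this section deals with the term $D\alpha$.
\end{remark}

\begin{lemma}\label{lem energy}
Suppose $|k|\le C_0$ and $\Box k\ge\gamma-b-\tr D\beta$, where $\gamma,b\ge0$ and $|\beta|^2\le\varepsilon\gamma$ with $\varepsilon\le1/8$. Then
$$\iint(\gamma+|\partial k|^2)\le C(C_0)\Big(1+\iint b+\varepsilon\iint|v|^2\Big).$$
\end{lemma}
\begin{proof}
By Proposition \ref{prop id}\eqref{id3},
$$-\frac d{dt}\int e^{-k}d\mu=\int e^{-k}(\Box k+|\partial k|^2)\,d\mu\ge\int e^{-k}\big(\gamma-b+|\partial k|^2-2|\beta||\partial k-v|\big)d\mu.$$
Now use $2|\beta||\partial k-v|\le\gamma/2+4\varepsilon|\partial k|^2+4\varepsilon|v|^2$ and integrate in time.
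\end{proof}

\begin{lemma}\label{lem static}
We have $\iint|\xi|^2=o(U)$ and $\iint(|v|^2+|T|^2)\le CU$.
\end{lemma}
\begin{proof}
Fix a small $\varepsilon>0$, and put $\bar r:=r+e^{-U}$, $\theta:=\bar r^{-\varepsilon}$ and $k:=\Phi/\theta$. By Lemma \ref{lem ell}, $|k|\le C$ independently of $\varepsilon$. We have $\partial_tk=\sigma-\varepsilon k/\bar r$ and $(\theta')^2/\theta''\le\varepsilon\theta$. So \eqref{average trace} and \eqref{CS} give
$$\Box k\ge\frac{\tr\Gamma}\theta-\frac{C\varepsilon}{\bar r}-C\bar r^\varepsilon\lambda-\tr D\frac\alpha\theta,\qquad\Big|\frac\alpha\theta\Big|^2\le C\varepsilon\frac{\tr\Gamma}\theta.$$
Here $\iint1/\bar r\le CU$. Also $\iint\bar r^\varepsilon\lambda=o(U)$, by \eqref{mass} and because $\lambda$ is bounded away from time $\tau$. Writing $V:=\iint|v|^2$, Lemma \ref{lem energy} gives $\iint|\partial k|^2\le C\varepsilon(U+V)$ for large $U$.

By Proposition \ref{prop id}\eqref{id3}, $\frac d{dt}\int k\,d\mu=\int(\partial_tk+\ip{\partial k,v})\,d\mu$. Hence, for large $U$,
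$$\iint|\xi|^2\le C+\iint\sigma\le C+C\varepsilon U+\iint|\partial k||v|\le C\sqrt\varepsilon\,(U+V).$$
Lemma \ref{lem entropy} gives $V\le2\iint|\xi|^2+CU$. Since $\varepsilon$ is arbitrarily small, the claims for $\xi$ and $v$ follow. The claim for $T$ follows from Proposition \ref{prop id}\eqref{id3}.
\end{proof}

From now on, we fix $\theta$ by
$$\theta(0)=0,\qquad\theta'(0)=1,\qquad\theta''=(\tau-t)^{-1/2}.$$
Then $\theta$, $\theta'$ and $\Phi$ are bounded, $\Gamma\ge g_0$, and $|\alpha|^2\le C\tr\Gamma$. Applying Lemma \ref{lem energy} to a small constant multiple of $\Phi$, we obtain
\begin{equation}\label{Gamma bound}
\iint(\tr\Gamma+|\partial\Phi|^2+|\alpha|^2)\le CU.
\end{equation}

\subsection{The boundary values of the random discs}
The next lemma shows that weak boundary regularity lets the interior of a disc control its boundary values. Let $d$ be the distance of $g_0$, and put
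$$[f]:=\oint\oint\frac{d(f(\zeta),f(\zeta'))}{|\zeta-\zeta'|^{5/4}}.$$

\begin{lemma}\label{lem boundary}
If a disc satisfies $(1-|z|^2)|f'|_{g_0}\le K$ and $[f]\le K$, then
$$\oint d(f(\varrho\zeta),f(\zeta))\le C(K)(1-\varrho)^{1/32}\qquad\text{for }1/2\le\varrho<1.$$
\end{lemma}
\begin{proof}
Put $\epsilon(z):=1-|z|$, $J:=(1-|z|^2)|f'|_{g_0}$ and $I:=\int_\DD\epsilon^{-17/16}J^2\,dS$. Then $I<\infty$ because $f$ has finite area. By the Cauchy--Schwarz inequality along radii, it suffices to show $I\le C(K)$.

For $y\in Y$, cutting off the logarithm of the coordinate distance to $y$ gives a function $l_y$ with $|l_y-\log d(\cdot,y)|\le C$ and $\ddb l_y\ge-Cg_0$, uniformly in $y$. Thus $l_y\circ f-CG_f$ is subharmonic. If $y=f(z)$, it stays subharmonic after subtracting $\log|b_z|$, where $b_z$ is the Blaschke factor vanishing at $z$. Let $P_z$ be the Poisson kernel. The Poisson inequality and concavity of the logarithm, applied to dilates of $f$, give
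$$d(f(z),y)\le Ce^{CG_f(z)}\oint P_z\,d(f,y),\qquad J(z)\le Ce^{CG_f(z)}\oint P_z\,d(f,f(z)).$$
Take $y=f(z/|z|)$ and put $\delta(z):=\oint P_z\,d(f,y)$. The triangle inequality yields $J\le Ce^{C_1G_f}\delta$. Since $P_z(\zeta)\le C\epsilon^{1/4}|\zeta-z/|z||^{-5/4}$, the mean of $\delta$ over each circle centred at $0$ is at most $CK\epsilon^{1/4}$.

Distinguishing whether or not $C_1G_f\le\frac18\log(1/\epsilon)$, and using $J\le K$, we find
$$J^2\le CK\epsilon^{-1/8}\delta+\frac{CK^2G_f}{\log(1/\epsilon)}.$$
Multiply by $\epsilon^{-17/16}$ and integrate over $\{\epsilon<\epsilon_0\}$. The first term contributes at most $CK^2$. The Green potential of $\epsilon^{-17/16}$ is at most $C\epsilon^{15/16}$, so by Fubini's theorem the second contributes at most $CK^2I/\log(1/\epsilon_0)$. Choose $\epsilon_0=\epsilon_0(K)$ to absorb this term, and use $J\le K$ on $\{\epsilon\ge\epsilon_0\}$.
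\end{proof}

\begin{lemma}\label{lem scales}
We have $\iint\sqrt{\lambda/r}=o(U)$.
\end{lemma}
\begin{proof}
The integral is linear in $\mu$, so it suffices to treat $\mu(t_0)=\delta_x$, uniformly in $x$. In this proof, we index measures and random discs by $r=t_0-t$. By Proposition \ref{prop discs}\eqref{m2}, the random discs issuing from the constant disc at $x$ satisfy $\EE\oint k(f_r)=\int k\,d\mu_r$ for continuous $k$.

Put $\bar\lambda(r):=\int\lambda\,d\mu_r$, so that $\int_0^{t_0}\bar\lambda\le U$. For $j\ge0$, let $r_j:=2^{-j}(t_0-s)/8$ and
$$\Lambda_j:=\int_{r_j/2}^{8r_j}\bar\lambda\,dr,\qquad c_j:=r_j^{-1/2}\int_{r_j}^{2r_j}\!\!\int\sqrt\lambda\,d\mu_r\,dr\le\sqrt{\Lambda_j}.$$
The range $r\ge2r_0$ contributes a bounded amount, so we must show $\sum c_j=o(U)$. By \eqref{schwarz}, the indices $j>CU$ also contribute a bounded amount. Since $\sum\Lambda_j\le4U$, the indices with $\Lambda_j>K$ contribute at most $4U/\sqrt K$. It therefore suffices to prove the following claim.

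\smallskip
\textit{For $K\ge1$ and $0<\delta<1/4$, all but $C(K,\delta)$ of the indices $j\le CU$ with $\Lambda_j\le K$ satisfy $c_j\le C\sqrt K\delta^{1/6}$.}
\smallskip

\textit{Step 1: choice of times.} Fix such an index $j$. Call $r\in[r_j/2,4r_j]$ \textit{good} if
$$\int_r^{r+r'}\bar\lambda\le\frac{Kr'}{\delta r_j}\qquad\text{for all }0<r'\le r_j.$$
By the one-sided maximal inequality, the other values of $r$ have measure at most $\delta r_j$. Choose good values $r^-\in[r_j/2,r_j]$ and $r^+\in[2r_j,4r_j]$. Let $\kappa$ solve $\Box\kappa=0$ with $\kappa=\iota$ at time $t_0-r^+$. Choose a good $r^0\in[r_j,2r_j]$ at which $\int|\iota-\kappa|\,d\mu_r$ is within $\delta$ of its supremum over the good values in this interval. Apply Proposition \ref{prop discs} to the finite set of times chosen in this way for all $j$.

\textit{Step 2: boundary regularity.} Let $r$ be one of the chosen values for the index $j$, and let $0<r'\le r_j$. Let $\kappa'$ be obtained from $\iota$ by running the heat flow from time $t_0-r-r'$ to time $t_0-r$. Since $|\Delta\iota|\le C\lambda$, Duhamel's formula gives
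$$\int|\iota-\kappa'|\,d\mu_r\le\frac{CKr'}{\delta r_j}.$$
By Proposition \ref{prop id}\eqref{id1} and \eqref{bloch}, the Dirichlet energy of $\kappa'\circ f_r$ is at most $Cr_j/r'$. This bounds the squared $H^{1/2}$ seminorm of its boundary values. So, for $|\vartheta|\le\pi$,
$$\EE\oint d\big(f_r(e^{\sqrt{-1}\vartheta}\zeta),f_r(\zeta)\big)\le\frac{CKr'}{\delta r_j}+C\Big(\frac{|\vartheta|r_j}{r'}\Big)^{1/2}.$$
Taking $r'=r_j|\vartheta/\pi|^{1/3}$ and integrating against $|\vartheta|^{-5/4}$, we get $\EE[f_r]\le CK/\delta$. Thus $[f_r]\le CK/\delta^2$ with probability at least $1-\delta$.

\textit{Step 3: the boundary rarely moves.} Consider discs centred at $x$ which satisfy the derivative bound in \eqref{bloch} and $[f]\le CK/\delta^2$. There are $p\in\mathbb N$ and $\varepsilon>0$, depending on $K$ and $\delta$, such that any two of them whose $p$-jets at $0$ differ by at most $\varepsilon$ satisfy $\oint d(f,\tilde f)\le\delta$. Indeed, Lemma \ref{lem boundary} reduces this to an inner circle, where it follows from normality and the identity theorem. Using a finite atlas makes $p$ and $\varepsilon$ uniform in $x$.

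The $p$-jets of our random discs form a martingale, which is bounded by \eqref{bloch}. Its increments are orthogonal, and the intervals $[r_j/2,4r_j]$ have bounded overlap. Hence, for all but $C(K,\delta)$ indices, the jets at $r^-$ and $r^0$ are within $\varepsilon$ of the jet at $r^+$ with probability at least $1-\delta$. For these indices,
\begin{equation}\label{frozen}
\EE\oint|\iota(f_{r^+})-\iota(f_r)|\le C\delta\qquad\text{for }r=r^-,r^0.
\end{equation}

\textit{Step 4: conclusion.} By Proposition \ref{prop discs}\eqref{m2}, the boundary value of $\kappa(t_0-r,f_r)$ is the conditional expectation of that of $\iota(f_{r^+})$. So \eqref{frozen} at $r^0$, and the choice of $r^0$, give
$$\int_{r_j}^{2r_j}\!\!\int|\iota-\kappa|\,d\mu_r\,dr\le C\delta r_j.$$
Conditional expectation minimises the mean square error, and $\Box|\kappa|^2=-2|\partial\kappa|^2$. So \eqref{frozen} at $r^-$ gives
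$$2\int_{r^-}^{r^+}\!\!\int|\partial\kappa|^2d\mu_r\,dr=\EE\oint|\iota(f_{r^+})-\kappa(t_0-r^-,f_{r^-})|^2\le C\delta.$$

Let $w$ be a component of $\iota-\kappa$, and put $\bar w:=(w^2+\delta^{2/3})^{1/2}$. Then $\Box\bar w\le C\lambda-\delta^{2/3}\bar w^{-3}|\partial w|^2$. Since $w=0$ at $r=r^+$, integration gives
$$\int_{r_j}^{2r_j}\!\!\int\bar w^{-3}|\partial w|^2d\mu_r\,dr\le CK\delta^{-2/3}.$$
The integral of $\bar w^3$ over the same range is at most $C\delta r_j$. By the Cauchy--Schwarz inequality, that of $|\partial w|$ is at most $C\sqrt{Kr_j}\,\delta^{1/6}$. As $\lambda\le C|\partial\iota|^2$, the claim follows.
\end{proof}

\subsection{The contradiction}

\begin{lemma}\label{lem drift}
We have $\iint|v^\sharp|_{g_0}=o(U)$.
\end{lemma}
\begin{proof}
Recall that $v=\xi+\partial h$ and $q=|\partial h|^2$. Fix $\Lambda\ge1$ and a smooth function $\chi:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Put
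$$p:=\frac{\chi(rq/\Lambda)}{\sqrt q},\qquad\nu:=p\,\partial h,\qquad X:=\nu^\sharp.$$
Then $|X|\le1$, and $X$ is supported in $\Sigma:=\{rq\ge\Lambda\}$. On $\Sigma$, we have $\cR^2/q+\cR\le C\Lambda^{-1/2}(r\cR^2+q)$. So Lemma \ref{lem entropy} gives
\begin{equation}\label{defect}
\iint1_\Sigma\,(\cR^2/q+\cR)\le C\Lambda^{-1/2}U.
\end{equation}

We first show that $X$ is almost holomorphic and almost divergence-free. By Proposition \ref{prop id}\eqref{id5}, we have $|\partial p|\le C\cR/q$ and $|\nabla\nu|\le C\cR/\sqrt q$ on $\Sigma$. Multiply the last inequality of Proposition \ref{prop id}\eqref{id5} by $p^2$ and integrate by parts. This gives
$$2\int p^2(\Delta_\mu h)^2d\mu\le\int\Big(p^2(\cR^2+2\cR q)+2p|\partial p||\partial q|+4p|\Delta_\mu h||\partial p|\sqrt q\Big)d\mu.$$
Absorbing the last term, we get $\int p^2(\Delta_\mu h)^2d\mu\le C\int1_\Sigma(\cR^2/q+\cR)\,d\mu$. The imaginary part of $\dv\partial h$ is that of $\ip{\partial h,\xi}$, so
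$$|\dv\nu|\le p|\Delta_\mu h|+|\xi|+|\partial p|\sqrt q.$$
By \eqref{defect} and Lemma \ref{lem static},
\begin{equation}\label{almost closed}
\iint(|\dv\nu|^2+|\nabla\nu|^2)\le C\Lambda^{-1/2}U+o(U).
\end{equation}

Next, $W=F+B\xi-T_\xi$, so $F+\frac12D\xi$ is the Hermitian part of $W+T_\xi$. Put $\beta:=\alpha-\frac12\partial\Phi-\frac12\theta\xi$. Then $\iint|\beta|^2\le CU$ by \eqref{Gamma bound}, and \eqref{average} gives
$$g_0\le\Gamma\le C(1+\cR+|T||\xi|)\,g+D\beta.$$
We evaluate this inequality on $(X,\ol X)$. We have $B\beta(X,\ol X)=\ol X(\beta(X))-\beta(\ol\partial_{\ol X}X)$ and $|\ol\partial X|=|\nabla\nu|$. Hence Proposition \ref{prop id}\eqref{id3} yields
$$\Big|\int D\beta(X,\ol X)\,d\mu\Big|\le2\int|\beta|\,(|\dv\nu|+|\nabla\nu|)\,d\mu.$$
By \eqref{defect}, \eqref{almost closed} and Lemma \ref{lem static}, it follows that $\iint|X|^2_{g_0}\le C\Lambda^{-1/4}U+o(U)$.

Finally, we have the pointwise bound
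$$|v^\sharp|_{g_0}\le\sqrt\lambda\,|\xi|+\sqrt q\,|X|_{g_0}+\sqrt{2\Lambda\lambda/r}.$$
By \eqref{mass} and Lemmas \ref{lem entropy}, \ref{lem static} and \ref{lem scales}, we obtain $\iint|v^\sharp|_{g_0}\le C\Lambda^{-1/8}U+o(U)$. Since $\Lambda$ is arbitrary, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm tech 2}]
Integrate \eqref{average trace} against $\mu$. Since $\Phi$ is bounded and $\Gamma\ge g_0$, we find
$$\frac U2\le\iint\tr\Gamma\le C+2\iint|\ip{\alpha,v}|.$$
Fix $t_1<\tau$, and write $\alpha=\alpha_1+\alpha_2$, where $\alpha_1(t):=\alpha(\min(t,t_1))$. Then $|\alpha_1|_{g_0}\le C(t_1)$. The proof of \eqref{CS}, together with Lemma \ref{lem ell}, gives $|\alpha_2|^2\le C\sqrt{\tau-t_1}\tr\Gamma$. By \eqref{Gamma bound} and Lemmas \ref{lem static} and \ref{lem drift},
$$\frac U2\le C(\tau-t_1)^{1/4}U+o(U),$$
with $C$ independent of $t_1$. This is impossible when $t_1$ is close to $\tau$.
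\end{proof}

\section{Proofs of Theorems \ref{thm cone} and \ref{thm flow}}\label{sec 4}

\begin{proof}[Proof of Theorem \ref{thm flow}]
For a curve $C$, put $\deg C:=-K_Y\cdot C$. By \eqref{flow} and Stokes' theorem, its normalised area is $A_t(C)=A_0(C)-t\deg C$. We use this formula to define $A_\tau(C)\ge0$.

By Theorem \ref{thm tech 2}, for each $s<\tau$ there is a rational curve $C_s$ with $A_s(C_s)\le(n+1)(\tau-s)$. Since $A_\tau(C_s)\ge0$, we get $\deg C_s\le n+1$, and hence $A_0(C_s)\le(n+1)\tau$. Since $A_0(C_s)\ge m(0)>0$, the degree is positive for $s$ near $\tau$. Thus $A_\tau(C_s)\to0$ as $s\to\tau$.

By Gromov compactness, a subsequence converges to a nonzero sum of rational curves, of total degree at most $n+1$, on which $A_\tau$ vanishes. Each component $C$ has $A_\tau(C)=0$, and so $\deg C=A_0(C)/\tau>0$. Any component has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cone}]
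We begin with two observations. First, curves of bounded area define only finitely many elements of $\NA(Y)$. Indeed, they form a relatively compact subset of the Barlet space, which meets finitely many irreducible components. On each component, the area with respect to any pluriclosed metric is positive, proper and pluriharmonic, and hence constant \cite{verbitsky}. The classes of pluriclosed metrics span $H^{1,1}_A(Y,\R)$, so the claim follows.

Second, an Aeppli class which is positive on $\NA(Y)\setminus\{0\}$ contains a pluriclosed metric. Otherwise, the Hahn--Banach theorem separates its representatives from the open cone of positive forms. The separating current is nonzero, positive and closed, and the class is nonpositive on it. It is nonzero in $\NA(Y)$ because $\omega$ is positive on it, a contradiction.

Choose one curve $C_i$ for each class of rational curves with $0<-K_Y\cdot C_i\le n+1$. The first observation gives countability and the finiteness assertion. The set $\mathcal B:=\{Z\in\NA(Y):[\omega]\cdot Z=1\}$ is compact, by weak compactness of positive currents. Let $\mathcal S\subseteq\mathcal B$ consist of the points with $K_Y\cdot Z\ge0$, together with the normalised classes of the $C_i$. The latter accumulate only where $K_Y$ vanishes, so $\mathcal S$ and its convex hull are compact. We must show that this hull is $\mathcal B$.

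Suppose not. Then some Aeppli class is positive on $\mathcal S$ and negative somewhere on $\mathcal B$. Adding a positive multiple of $[\omega]$, we obtain a class $\gamma$ which is positive on $\mathcal S$ and has minimum $0$ on $\mathcal B$. The class $c_1(Y)$ is positive on $\mathcal B\cap\{\gamma=0\}$. So, for small $\varepsilon>0$, the class $\gamma+2\pi\varepsilon c_1(Y)$ is positive on $\mathcal B$, and it contains a pluriclosed metric $\omega_0$.

The class $\gamma$ contains no metric, so the flow starting at $\omega_0$ has $\tau\le\varepsilon$. By Theorem \ref{thm flow}, some $C_i$ satisfies
$$\gamma\cdot C_i+2\pi(\varepsilon-\tau)\,c_1(Y)\cdot C_i=0.$$
This contradicts $\gamma\cdot C_i>0$ and $c_1(Y)\cdot C_i>0$.
\end{proof}

\appendix
\section{The evolution equations}\label{sec A}
We compute in a unitary frame and sum over repeated indices. Let $S$ be the second Chern--Ricci tensor. We use two standard identities for pluriclosed metrics \cite{ST10}, both of which follow by expanding in coordinates:
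$$S_{i\bar j}=\rho_{i\bar j}+T_{ip\bar q}\ol{T_{jp\bar q}},\qquad\tr B\eta=-\tfrac12|T|^2.$$

\begin{proof}[Proof of Proposition \ref{prop id}]
For a $(1,0)$-form $\alpha$, define
$$(L\alpha)_i:=\partial_i\tr B\alpha+g^{p\bar q}\partial_{\bar q}(\partial_p\alpha_i-\partial_i\alpha_p)=\nabla_p\nabla_{\bar p}\alpha_i-T_{ip\bar k}(B\alpha)_{k\bar p}.$$
Since $\nabla_{\bar p}\nabla_p\alpha_i=\nabla_p\nabla_{\bar p}\alpha_i+S_{i\bar k}\alpha_k$, completing the square gives (cf.\ \cite{S16})
\begin{equation}\label{bochner}
\Delta|\alpha|^2=|\nabla\alpha|^2+|M\alpha|^2+2\re\ip{L\alpha,\alpha}+\rho(\alpha^\sharp,\ol{\alpha^\sharp}).
\end{equation}
Along the flow, this becomes
\begin{equation}\label{bochner t}
\Box|\alpha|^2=-|\nabla\alpha|^2-|M\alpha|^2+2\re\ip{\partial_t\alpha-L\alpha,\alpha}.
\end{equation}
Note that $L\partial k=\partial\Delta k$. So if $\Box k=0$, then $\Box((t-t')|\partial k|^2+k^2)\le0$. This proves \eqref{id1}.

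For \eqref{id2}, write $\xi=\xi_\phi$ and $F=F_\phi$. The equation for $\phi$ says $\partial_t\phi=-\tr B\xi$. This gives the first identity. The second follows because $F=-\ddb(\log\det g-2\phi)$. Hence
$$\Box\tr F=\tr(\rho F)=|\rho|^2-2\re\tr(\rho(B\xi)^*).$$
Since $F$ is closed, $\partial_tT_{ip\bar q}=\partial_{\bar q}(\partial_p\xi_i-\partial_i\xi_p)$. Therefore $\partial_t\xi_i=(L\xi)_i+\rho_{q\bar p}T_{ip\bar q}$, and \eqref{bochner t} gives
$$\Box|\xi|^2=-|\nabla\xi|^2-|M\xi|^2+2\re\tr(\rho T_\xi).$$
Subtracting, we find $\Box R_\phi=|\nabla\xi|^2+|\rho-M\xi|^2$.

The first claim of \eqref{id3} is integration by parts in coordinates. Applied to $\eta$, it gives $\frac12\int|T|^2d\mu=\int\ip{\eta,v}\,d\mu$. The second claim follows because $|\eta|\le C|T|$.

For \eqref{id4}, note that $F_\psi=F-2\ddb h$. By \eqref{id3},
\begin{equation}\label{F identity}
\int R_\psi\,d\mu=\int\big(\tr F+2\re\ip{\partial h,v}-|v|^2\big)d\mu=\int(R_\phi+|\partial h|^2)\,d\mu.
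\end{equation}
Next, $e^h$ is the density of $\mu$ with respect to $e^{-\phi}dV_g$, and $\partial_t\log(e^{-\phi}dV_g)=-\tr F-\tr B\xi$. Hence
$$\frac d{dt}\int h\,d\mu=\int\big(\tr F+\re\ip{\partial h-\xi,v}\big)d\mu=\int(R_\phi+|\partial h|^2)\,d\mu.$$
To differentiate $\int R_\psi\,d\mu$ at a time $t'$, apply \eqref{F identity} to the solution of $\Box\phi=\frac12|T|^2$ on $t\ge t'$ with $\phi(t')=\psi(t')$. For this choice, $\int|\partial h|^2d\mu$ vanishes to second order at $t'$. By \eqref{id2}, the derivative at $t'$ is $\int\cR_\psi^2\,d\mu$.

Finally, for \eqref{id5}, put $\alpha:=\partial h=v-\xi$ and $Z:=\alpha^\sharp$. Since $M\alpha=W_\phi-W_\psi$, we have $|\nabla\alpha|^2+|M\alpha|^2\le\cR^2$. The identity $\nabla_p\alpha_i=\nabla_i\alpha_p+T_{ip\bar k}\alpha_k$ and the product rule give
\begin{gather*}
\partial_pq=(\nabla_i\alpha_p)\,\ol{\alpha_i}+(M\alpha)_{p\bar k}\,\alpha_k,\\
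2\re\big\langle\partial\re\ip{\alpha,v},\alpha\big\rangle-\re\ip{\partial q,v}=\re\big(Mv(Z,\ol Z)+\nabla v(Z,Z)\big).
\end{gather*}
The first line bounds $|\partial q|$. Combining the second with \eqref{bochner}, we obtain
$$\Delta_\mu q-2\re\ip{\partial\Delta_\mu h,\alpha}=|\nabla\alpha|^2+|M\alpha|^2+\re\big(W_\psi(Z,\ol Z)-\nabla v(Z,Z)\big),$$
which implies the last inequality.
\end{proof}

\end{document}
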